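\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\Eff}{\overline{\operatorname{Eff}}}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}

\title[The effective cone of a blown-up symmetric product]
{The shape of the effective cone of the blow-up of the symmetric product of a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\tilde C^{(2)}$ be the blow-up at a point $p\oplus q$ of the second symmetric product of a curve $C$ of genus $g\geq1$. For a very general curve and point, we prove that the boundary of the pseudo-effective cone contains a circular arc if $g\geq25$, and we determine the whole boundary, except for one short arc, if $g\geq156$. We also prove that the cone is non-polyhedral for every curve, as soon as $p-q$ is not torsion.
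\end{abstract}

\maketitle

\section*{Introduction}

Describing the pseudo-effective cone of the blow-up of a surface at a point amounts to computing the Seshadri constants of all ample classes at that point. Let $C$ be a smooth complex projective curve of genus $g\geq1$, and let $\tilde C^{(2)}$ be the blow-up of $C^{(2)}$ at $p\oplus q$. Laface and Ugaglia~\cite{LU} proved that $\Eff(\tilde C^{(2)})$ is not polyhedral when the curve and the point are very general. Their proof, by specialization to hyperelliptic curves, does not tell what the cone looks like. They ask whether there are infinitely many negative curves, as happens for $g=1$ by~\cite{Fu}.

In this paper we determine almost all of this cone when $g$ is large. Let $x$ be the class of the curves $C_p=\{p\oplus r\mid r\in C\}$, let $\Delta$ be the diagonal and $E$ the exceptional curve, and put $\eta=x-\Delta/2$. For very general $C$ the classes $x,\eta,E$ form an orthogonal basis of $N^1(\tilde C^{(2)})_\bR$, with squares $1,-g,-1$. If moreover $g\geq10$, the class $x+s\eta$ is nef exactly when $-1/g\leq s\leq1/\sqrt g$. This follows from~\cite{Ko,CK} and from Nagata's conjecture, recently proved in~\cite{OA1}. Consider the classes of square zero
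\[
 D_s=x+s\eta-\sqrt{1-gs^2}\,E .
\]
The cone $\Eff(\tilde C^{(2)})$ contains $\mathcal P=Q+\bR_{\geq0}E+\bR_{\geq0}\Delta$, where $Q$ is the closed positive light cone. Equality holds if and only if $D_s$ is nef for all $s\in[-1/g,1/\sqrt g]$.

\begin{introthm}\label{thm:1}
Let $C$ be a very general curve of genus $g$ and let $p\oplus q$ be a very general point. The class $D_s$ is nef in the following cases:
\begin{enumerate}
\item $g\geq25$, and either $s=-1/g$ or $-1/(g+4)\leq s\leq0$;
\item $g\geq156$ and $0\leq s\leq1/\sqrt g$.
\end{enumerate}
In particular, for $g\geq25$ the cone $\Eff(\tilde C^{(2)})$ has a circular arc of extremal rays. For $g\geq156$, every pseudo-effective class outside $\mathcal P$, and so every negative curve other than $E$ and $\Delta$, is negative on some $D_s$ with $-1/g<s<-1/(g+4)$.
\end{introthm}

Equivalently, for these values of $s$ the Seshadri constant of $x+s\eta$ at a very general point is the maximal one, $\sqrt{1-gs^2}$. For instance that of $gx-\eta$ is $\sqrt{g(g-1)}$. The first irrational Seshadri constants were found only recently, see~\cite{LU2,Rol}. In genus one the negative curves accumulate at $D_0$, whereas for $g\geq156$ there are none near that ray.

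We do not prove that $\Eff(\tilde C^{(2)})=\mathcal P$. The interval $(-1/g,-1/(g+4))$, of length less than $4/g^2$, remains undecided, and so the question of~\cite{LU} is confined to it but not settled. The bounds on $g$ are not meant to be optimal. Non-polyhedrality itself needs no assumption on the curve, as our second result shows. It contains both Theorems~1 and~2 of~\cite{LU}.

\begin{introthm}\label{thm:2}
Let $C$ be any smooth projective curve of genus $g\geq1$. If $p-q$ is not torsion in $\Pic^0(C)$, then $\Eff(\tilde C^{(2)})$ is not polyhedral.
\end{introthm}

To prove Theorem~\ref{thm:1} we lower the genus by degenerating to nodal curves. For $s>0$ each node gives a general multiple point, as in~\cite{CK,Ro}. We treat these points with the theta function degenerations of~\cite{OA1,OA2}, in the form given by Tevelev~\cite{Te} and Ito~\cite{It}, and with Dumnicki's cutting method~\cite{Du}. For $s<0$ the nodes give conditions at points of the diagonal, which are not general. The two new ingredients deal with this case: a node can split such a condition in an arbitrary real proportion (Proposition~\ref{prop:node}), and pairs of such conditions can be collided without loss of volume (Proposition~\ref{prop:pairs}).

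Section~\ref{sec:pre} collects the interpolation results. Section~\ref{sec:sym} contains the degeneration of the symmetric product, and Section~\ref{sec:ell} the geometry of the genus one case. The two theorems are proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:pre}

We work over $\bC$. On a smooth projective surface, a non-zero class $D$ on the boundary of $Q$ is nef if and only if it is not big. Indeed, if $D\cdot\Gamma<0$ for a curve $\Gamma$, then $D-\varepsilon\Gamma$ is in the interior of $Q$ for small $\varepsilon>0$.

In an irreducible family, the dimension of a linear system is smallest at a general member. A sequence of finite-dimensional spaces of holomorphic functions \emph{converges} if suitable bases converge locally uniformly to linearly independent functions. Subspaces then have limits of the same dimension along a subsequence, and vanishing conditions pass to the limit. We use two kinds of limits.

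Let $V$ be a finite-dimensional space of sections of a line bundle, and let $\Lambda$ be a smooth irreducible curve with local equation $w$. Let $V_j$ be the space of coefficients of $w^j$ of the sections vanishing to order at least $j$ along $\Lambda$. Then $\gr V=\bigoplus V_jw^j$ is a space of sections on the normal bundle of $\Lambda$. A basis adapted to the filtration shows that $V$ converges to $\gr V$ under the substitution $w\mapsto tw$, as $t\to0$.

For $0<t<1$ and $\lambda\in\bC^*$, let $\Theta_t(n,\lambda)$ be the space of holomorphic functions on $\bC^*$ with $f(tz)=\lambda z^{-n}f(z)$. These are the spaces of sections of the line bundles of degree $n$ on $\bC^*/t^{\bZ}$. If $|\lambda|=t^{-c}$, the Laurent coefficients satisfy $|a_{i+n}|=t^{i+c}|a_i|$. Normalizing the largest coefficient in each residue class modulo $n$, we get the following.

\begin{lemma}\label{lem:theta}
If $t\to0$ and $c\to c_0$, then along a subsequence $\Theta_t(n,\lambda)$ converges to a space of Laurent polynomials with exponents in $[-c_0,n-c_0]$.
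\end{lemma}

\begin{definition}
A space of sections \emph{bounds} $(m_1,\dots,m_r)$ if none of its non-zero elements has multiplicities strictly greater than $m_1,\dots,m_r$ at $r$ general points. A polygon $P\subseteq\bR^2$ bounds the sequence if the span of the monomials $z^iw^j$ with $(i,j)\in P$ does.
\end{definition}

If a limit of spaces bounds a sequence, so do almost all of them. We write $m^k$ for $k$ entries equal to $m$, and $T(A,B)$ for the triangle with vertices $(0,0)$, $(A,0)$, $(0,B)$. The next lemma is known, see~\cite{It,Du}.

\begin{lemma}\label{lem:toric}
\leavevmode
\begin{enumerate}
\item Let $P$ be a triangle, or a convex quadrilateral with a vertical diagonal, of horizontal width $A$ and area $AB/2$. Any non-zero Laurent polynomial with exponents in $P$, expanded at $(1,1)$, contains a monomial $(z-1)^i(w-1)^j$ with $(i,j)\in T(A,B)$. Moreover $P$ bounds whatever $T(A,B)$ bounds.
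\item $T(km,m)$ bounds $(m^k)$.
\item If a line cuts $P$ into $P'$ and $P''$, which bound $\mathbf m'$ and $\mathbf m''$, then $P$ bounds $(\mathbf m',\mathbf m'')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $f=\sum z^if_i(w)$ have order $j$ along $w=1$. The coefficient of $(w-1)^j$ only involves indices $i$ for which $f_i$ has at least $j+1$ monomials. The corresponding vertical slices of $P$ have length at least $j$, so these indices lie in an interval of length $A(1-j/B)$. Hence the coefficient has order at most $A(1-j/B)$ at $z=1$. Passing to $\gr$ along $w=1$ and then along $z=1$ gives the last assertion.

(2) Put the points on the line $w=1$. If $f=(w-1)^jf_1$ with $f_1(z,1)\neq0$, then $f_1(z,1)$ has degree at most $k(m-j)$. So it cannot have $k$ zeros of order greater than $m-j$.

(3) Choose an integral linear form $\lambda$ and a number $c$ such that $\lambda<c$ at the lattice points of $P'$ and $\lambda>c$ at the other lattice points of $P$. Translate the second set of points by the one-parameter subgroup $t^\lambda$. In the jet matrix, divide the corresponding rows by $t^c$, and divide the column of each exponent $\xi\notin P'$ by $t^{\lambda(\xi)-c}$. As $t\to\infty$ we get a block diagonal matrix with injective blocks.
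\end{proof}

Part (1) of the next lemma is the key step of~\cite{OA1,OA2}, compare~\cite[Prop.~8.1]{It}.

\begin{lemma}\label{lem:triangle}
Let $H=\min(A/2,B/3)$.
\begin{enumerate}
\item If $AB=km^2$ and $H\geq m$, then $T(A,B)$ bounds $(m^k)$.
\item If $AB=km^2+m'^2$ and $H\geq\max(2m,m')$, then $T(A,B)$ bounds $(m^k,m')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $B_1=AB/H=\max(3A,2B)\geq6H$. We claim that it suffices to find a triangle, with horizontal base $B_1$ and height $H$, all of whose translates bound the given sequence.

Give $z,w$ the weights $1/A,1/B$, and let $V$ be the space of polynomials of weight at most $1$. The equation of a smooth cubic $\Lambda\colon z^2=w^3+\lambda w+\mu$ has weight $1/H$. So the elements of $V_j$ are restrictions of polynomials of weight at most $1-j/H$, and they have a pole of order at most $B_1(1-j/H)$ at the point at infinity $o$. Fix $0<c<1$. Take $\Lambda\simeq\bC^*/t^\bZ$, with $o$ the zero of a generator $\vartheta$ of $\Theta_t(1,t^{-c})$. We can assume that $\vartheta\to1$, and we have $H^0(\Lambda,no)=\vartheta^{-n}\Theta_t(n,t^{-nc})$. By Lemma~\ref{lem:theta}, $\gr V$ tends to a space of Laurent polynomials with exponents in the triangle with vertices $(0,H)$, $(-cB_1,0)$, $((1-c)B_1,0)$. Since $B_1>H$, by varying $c$ and applying the maps $(i,j)\mapsto(i+ej,j)$, $e\in\bZ$, we obtain any triangle with this base and height, up to translation. This proves the claim.

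(1) Since $B_1\leq km$, we can choose the triangle to have horizontal width $km$, and apply Lemma~\ref{lem:toric}(1),(2).

(2) We can assume $m'>0$. Put $\beta=m'^2/H\leq m'$, and choose the triangle with apex $(0,H)$ and base $[m'-\beta,m'-\beta+B_1]\times\{0\}$. Cut it along the line through the apex and $(m',0)$. The left piece has horizontal width $m'$ and area $m'^2/2$, so it bounds $(m')$. By Lemma~\ref{lem:toric}(1), with the variables exchanged, the right piece bounds whatever $T(H,B_1-\beta)$ bounds. Since $B_1-\beta\geq5H$ and $H/2\geq m$, it bounds $(m^k)$ by (1). We conclude by Lemma~\ref{lem:toric}(3).
\end{proof}

\begin{lemma}\label{lem:limit}
Let $\Sigma$ be a finite set of linear conditions on jets at points of $\bC^2$. Assume that no non-zero polynomial with exponents in
\[
 R=\{(i,j)\mid i\geq0,\ 0\leq j\leq a,\ i+cj<\kappa\}
\]
satisfies $\Sigma$. Let $f_t$ be polynomials of degree at most $a$ in $w$, whose coefficients are holomorphic on a disc around $z=0$, and let $f_t\to f$. If $f_t(\epsilon_tz,|\epsilon_t|^cw)$ satisfies $\Sigma$, where $0\neq\epsilon_t\to0$, then no monomial of $f$ has exponent in $R$.
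\end{lemma}

\begin{proof}
Fix a lattice point $(i,j)\in R$. Some linear combination of the conditions takes the value $1$ on $z^iw^j$ and $0$ on the other monomials of $R$. Its values on the remaining monomials grow at most exponentially. Applying it to $f_t(\epsilon_tz,|\epsilon_t|^cw)$ and using Cauchy's inequalities, we see that the coefficient of $z^iw^j$ in $f_t$ is $O(|\epsilon_t|^{\kappa-i-cj})$.
\end{proof}

Fix points $(z_i,w_i)$ with distinct $z_i$, weights $\nu_i>0$ with sum $\nu$, and a real number $c\leq\nu$. Let $v_i$ be the monomial valuation with $v_i(z-z_i)=1$ and $v_i(w-w_i)=\nu_i$. Let $\deg_c$ be the weighted degree with $\deg_cz=1$ and $\deg_cw=c$. If $f$ is irreducible of degree one in $w$, then $v_i(f)\leq\nu_i$, and $v_i(f)=0$ unless $f(z_i,w_i)=0$. The next lemma is an elementary form of the semistability of the symmetric powers of a semistable parabolic bundle, see~\cite{MS}.

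\begin{lemma}\label{lem:disc}
Assume that $\deg_cf-\sum v_i(f)\geq(c-\nu)/2$ for all irreducible $f\in\bC[z,w]$ of degree one in $w$. Then $\deg_cf-\sum v_i(f)\geq a(c-\nu)/2$ for all non-zero $f$ of degree at most $a$ in $w$.
\end{lemma}

\begin{proof}
As $c\leq\nu$, it suffices to prove the inequality with $a$ replaced by $e=\deg_wf$. Both sides are then additive, so we can assume $f$ irreducible. The case $e=0$ is clear. If $e\geq2$, the discriminant $\delta(z)$ of $f$ with respect to $w$ is not zero. It is invariant under translations of $w$, and it has degree $2e-2$ and weight $e(e-1)$ in the coefficients. Therefore
\[
 \deg\delta\leq(2e-2)\deg_cf-ce(e-1),\qquad
 \ord_{z_i}\delta\geq(2e-2)v_i(f)-\nu_ie(e-1),
\]
and we conclude by $\deg\delta\geq\sum\ord_{z_i}\delta$.
\end{proof}

A function has a \emph{zero of type $(h,\ell)$} at $(z_0,w_0)$ if its Taylor expansion only involves monomials $(z-z_0)^i(w-w_0)^j$ with $i/h+j/\ell\geq1$. For $\ell\geq h$ this depends only on the point and on the curve $z=z_0$.

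Fix real numbers $a\geq2h>0$ and $0<j_0<a$. Let $\omega$ be the function on $[0,a]$ which is affine on $[0,j_0]$ and on $[j_0,a]$, with $\omega(0)=\omega(a)=0$ and $\omega(j_0)=1$.

\begin{definition}
A triple $(\phi,\ell,\ell')$, where $\phi\colon[0,a]\to\bR_{\geq0}$, is \emph{admissible} if it is of one of the following types:
\begin{enumerate}
\item[(I)] $\ell=\ell'=a$, and $\phi$ is affine with $\phi(0)+\phi(a)=2h$;
\item[(II)] $\ell=\ell'=a$, and $\phi=\rho+2(h-\rho)\omega$ with $0\leq\rho\leq h$;
\item[(III)] $\ell=a\geq\ell'>0$, and $\phi$ is affine with $\phi(0)=h$ and $\phi(a)=h\ell'/a$.
\end{enumerate}
In all cases $\int_0^a\phi=h(\ell+\ell')/2$.
\end{definition}

\begin{proposition}\label{prop:pairs}
Let $U$ be a disjoint union of discs with centres $\xi_1,\dots,\xi_r$, and let $(\phi_k,\ell_k,\ell'_k)$, $1\leq k\leq r$, be admissible triples. Consider sequences of points $\xi_{t,k}\neq\xi'_{t,k}$ tending to $\xi_k$. For each integer $0\leq j\leq a$, consider a sequence of spaces $W_{t,j}$ of holomorphic functions on $U$ converging to $W_j$. Assume that
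\[
 \sum_k\ord_{\xi_k}f<\sum_k\phi_k(j)\qquad\text{for all $j$ and all }0\neq f\in W_j.
\]
Then there exist $t$ and numbers $w_k,w'_k$ such that no non-zero element of $\bigoplus_jW_{t,j}w^j$ has zeros of type $(h,\ell_k)$ at $(\xi_{t,k},w_k)$ and of type $(h,\ell_k')$ at $(\xi'_{t,k},w'_k)$ for all $k$.
\end{proposition}

\begin{proof}
Let $(\phi,\ell,\ell')$ be of type (I) or (III), and write $\phi(j)=\phi(0)-cj$. Let $\Sigma$ consist of a zero of type $(h,\ell)$ and one of type $(h,\ell')$. We place them at $(0,1)$ and $(1,-1)$ for type (I), and at $(0,0)$ and $(1,1)$ for type (III). We first show that a non-zero polynomial $f$ of degree at most $a$ in $w$ satisfying $\Sigma$ contains a monomial $z^iw^j$ with $i\geq\phi(j)$.

For type (I) we use Lemma~\ref{lem:disc} with $\nu_1=\nu_2=h/a$, so that $|c|\leq\nu\leq1$. To check its hypothesis, let $f_1$ be irreducible of degree one in $w$. If $f_1$ involves $z$, then $\deg_cf_1-v_1(f_1)-v_2(f_1)$ is at least $1+\min(0,c)-\nu$. If $f_1=w\mp1$ it equals $\max(0,c)-\nu/2$, and otherwise it is at least $c$. All three numbers are at least $(c-\nu)/2$. The lemma gives $\deg_cf\geq2h+a(c-\nu)/2=\phi(0)$, as required.

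For type (III), assume that there is no such monomial. By the condition at $(0,0)$, the exponents of $f$ lie in the triangle with vertices $(h,0)$, $(0,a)$, $(h\ell'/a,a)$, and off its right side. This triangle has horizontal width $h$ and area $h\ell'/2$. Lemma~\ref{lem:toric}(1), applied to a slightly smaller homothetic triangle, contradicts the condition at $(1,1)$.

Now put $\epsilon=\xi'_{t,k}-\xi_{t,k}$, and let $c$ be as above for $\phi_k$. We choose $(w_k,w'_k)=(|\epsilon|^c,-|\epsilon|^c)$ for type (I) and $(0,|\epsilon|^c)$ for type (III). For type (II) we use the affine function with end values $2h-\rho$ and $\rho$, which is of type (I), and we take $(1+|\epsilon|^c,1-|\epsilon|^c)$. If the statement fails, a limit of solutions gives $0\neq f=\sum f_jw^j$ with $f_j\in W_j$. By Lemma~\ref{lem:limit},
\begin{equation}\label{eq:orders}
 \ord_{\xi_k}f_j\geq\phi_k(j)\qquad\text{for all }j
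\end{equation}
at the centres of type (I) and (III).

At a centre of type (II), let $P_i(w)$ be the coefficient of $(z-\xi_k)^i$ in $f$, and apply Lemma~\ref{lem:limit} with the coordinate $w-1$. We get $P_i=0$ for $i<\rho$. If $i=\rho+2(h-\rho)\theta<2h-\rho$, with $0\leq\theta<1$, we get that $P_i$ has order at least $a(1-\theta)$ at $w=1$. The set $J$ of integers with $\omega(j)>\theta$ has at most $\lceil a(1-\theta)\rceil$ elements, so $(w-1)^{|J|}$ divides $P_i$. By Vandermonde, the coefficients of $P_i$ with index in $J$ are then linear combinations of the others.

Replace each $f_j$ by $\lambda^{-\omega(j)}f_j$, normalize, and let $\lambda\to+\infty$. The limit is a non-zero element of $\bigoplus W_jw^j$ which still satisfies~\eqref{eq:orders} at the centres of type (I) and (III). Since $\omega$ is larger on $J$ than off $J$, the coefficients of $P_i$ with index in $J$ tend to zero. So the limit satisfies~\eqref{eq:orders} at the centres of type (II) as well. This contradicts the hypothesis.
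\end{proof}

\section{Degenerating the symmetric product}\label{sec:sym}

Fix an auxiliary point $o\in C$. For integers $d,m$, with $m$ even, let
\[
 V(d,m)=H^0\bigl(C^{(2)},(d+m)C_o-\tfrac m2\Delta\bigr).
\]
The class of this divisor is $dx+m\eta$. Its sections are symmetric meromorphic functions $f$ on $C\times C$ of order at least $m$ along the diagonal.

Let $m<0$ and $\ell\geq|m|$. A \emph{diagonal zero of length $\ell$} is a zero of type $(|m|/2,\ell)$ at a point of $\Delta$, in coordinates $(z,w)$ with $\Delta=\{z=0\}$. Let $u$ be a local coordinate on $C$, and write
\[
 \Phi=(u-u')^{-m}f=\sum_\rho\Phi_\rho(u)(u'-u)^\rho .
\]
Since $(u-u')^2$ is an equation of $\Delta$, a diagonal zero at $u_0\oplus u_0$ means that
\begin{equation}\label{eq:diag}
 \ord_{u_0}\Phi_\rho\geq\ell\,(1-\rho/|m|)\qquad\text{for all }\rho .
\end{equation}
A \emph{system} is a subspace of $V(d,m)$ defined by multiplicities at finitely many points off $\Delta$ and, if $m<0$, by finitely many diagonal zeros. Its \emph{general dimension in genus $g$} is its dimension when the curve and all the points are general. Part (1) below goes back to~\cite{CK,Ro}.

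\begin{proposition}\label{prop:node}
The general dimension of a system in genus $g$ is at most the general dimension in genus $g-1$ of the system obtained by any of the following operations:
\begin{enumerate}
\item if $m>0$, adding a point of multiplicity $m$;
\item if $m<0$, adding two diagonal zeros of length $|m|$;
\item if $m<0$, replacing a diagonal zero of length $\ell$ by two, of lengths $|m|+\lambda\ell$ and $|m|+(1-\lambda)\ell$, where $0<\lambda<1$ is any real number.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $C'$ be a general pointed curve of genus $g-1$, with two more general points $r,r'$. Let $u,v$ be coordinates centred at $r,r'$, on disjoint discs of radius $2$ containing no other marked point. For small $t>0$, remove the discs $|u|\leq t/2$ and $|v|\leq t/2$ and glue by $uv=t$. We obtain a curve $C_t$ of genus $g$ containing the annulus $A=\{t/2<|u|<2\}$. It also contains the complement $Y\subseteq C'$ of the discs $|u|<1/2$ and $|v|<1/2$.

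Let $f$ be in the system on $C_t$, with sup norm $1$ on $Y\times Y$ for a fixed metric on the line bundle. The function $\Phi=\sum c_{ij}u^iu'^j$ is holomorphic on $A\times A$. Consider the four tori $|u|,|u'|\in\{1,t\}$. Near the torus $|u|=|u'|=t$ we have $\Phi=O(t^{-m})$, because $u-u'=-t(v-v')/(vv')$. Near the other three $\Phi$ is bounded. Hence
\[
 c_{ij}=O\bigl(\min(1,t^{-i},t^{-j},t^{-i-j-m})\bigr).
\]
In the coordinates $(u,v')$ we have $u^m\Phi=(1-t/(uv'))^{-m}f$. The coefficient of $u^iv'^j$ in this function is
\[
 t^{-j}c_{i-m,-j}=O\bigl(\min(1,t^{-i},t^{-j},t^{m-i-j})\bigr).
\]
The same estimates hold with $u$ and $v$ exchanged. Where only one of the two points is near the node, we use the maximum principle in that variable. It follows that $f$ is bounded on compact subsets of $(C'\setminus\{r,r'\})^2$, independently of $t$, and that its limits extend to elements of $V(d,m)$ on $C'$. So along a subsequence the systems converge to a subspace of $V(d,m)$ of the same dimension.

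By the second estimate the limits of $f$ have multiplicity at least $m$ at $(r,r')$, which gives (1). By the first one the limits of $\Phi$ have multiplicity at least $-m$ at $(r,r)$. The same holds at $(r',r')$, which gives (2).

For (3), put the diagonal zero at $u=t^\lambda$. Fix $\rho<|m|$ and let $e=\lceil\ell(1-\rho/|m|)\rceil$. By Cauchy's formula, $u^\rho\Phi_\rho$ is $O(1)$ on $|u|=1$ and $O(t^{|m|})$ on $|u|=t$. Thus $u^\rho\Phi_\rho/(u-t^\lambda)^e$ is holomorphic on $A$, and its $i$-th Laurent coefficient is $O(t^{|m|-\lambda e-i})$. So in the limit
\[
 \ord_0\Phi_\rho\geq|m|-\rho+(1-\lambda)e\geq\bigl(|m|+(1-\lambda)\ell\bigr)(1-\rho/|m|).
\]
This is a diagonal zero of length $|m|+(1-\lambda)\ell$ at $r\oplus r$. As the original zero is at $v=t^{1-\lambda}$, we likewise get one of length $|m|+\lambda\ell$ at $r'\oplus r'$.
\end{proof}

\begin{corollary}\label{cor:lengths}
Let $m<0$, and let $\ell_1,\dots,\ell_e>|m|$ be real numbers with sum $2(g-1)|m|$, where $e\leq g-1$. The general dimension of a system in genus $g$ is at most the general dimension in genus one of the system obtained by adding diagonal zeros of lengths $\ell_1,\dots,\ell_e$.
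\end{corollary}

\begin{proof}
Assume $\ell_1\geq\dots\geq\ell_e$ and put $L_k=\ell_1+\dots+\ell_k-2(k-1)|m|$. The sequence $L_k$ is concave, with $L_1=\ell_1$ and $L_e=2(g-e)|m|$, so all its terms exceed $|m|$. Apply operation (2) exactly $g-e$ times, and let the new zeros collide. By~\eqref{eq:diag} their lengths add up, so we reach genus $e$ with a zero of length $L_e$. Then for $k=e,\dots,2$ use operation (3) to replace $L_k$ by $L_{k-1}$ and $\ell_k$.
\end{proof}

\section{The genus one case}\label{sec:ell}

In every genus, the strict transforms $\tilde C_p$ and $\tilde C_q$ are disjoint curves in the nef class $F=x-E$. Assume now $g=1$. Then $C^{(2)}$ is ruled over $\Pic^2(C)$, with fibre class $G=x+\eta$. Contracting the strict transform $E_0\equiv G-E$ of the fibre through $p\oplus q$, we obtain the ruled surface $X=\bP(\cO\oplus\cO(p-q))$. Its automorphism group is transitive on the complement of the sections $\tilde C_p$ and $\tilde C_q$, so the image of $E_0$ is a general point. We have
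\begin{equation}\label{eq:X}
 dx+m\eta-nE=(d-m)F+bG-(b-m)E_0,\qquad\text{where } b=d-n.
\end{equation}

\begin{proposition}\label{prop:ruled}
Let $\alpha,b,m>0$ and $m'\geq0$ be rational numbers with $2\alpha b=km^2+m'^2$, and put $H=\max(2m,m')$. Assume that $vb\geq H$ and $\alpha\geq3vH$ for some positive integer $v$. Then $\alpha F+bG-m(E_1+\dots+E_k)-m'E'$ is nef on the blow-up of a very general $X$ at $k+1$ very general points.
\end{proposition}

\begin{proof}
The hypotheses are homogeneous. So to show that the class is not big we can assume that all numbers are integers, and it suffices to find one $X$ and one line bundle of class $\alpha F+bG$ whose sections bound $(m^k,m')$. On a suitable $X$ over $\bC^*/t^\bZ$ these sections form the space $\bigoplus_{j=0}^\alpha\Theta_t(b,t^{-cj})w^j$, where $c\in\bR$ is arbitrary. By Lemma~\ref{lem:theta} it tends to a space of Laurent polynomials with exponents in a parallelogram with horizontal base $b$, height $\alpha$ and arbitrary slope. Choose $c$ so that one diagonal is the vector $(\alpha/v,\alpha)$. After a unimodular change of coordinates this diagonal is vertical of length $\alpha/v$, and the horizontal width is $2vb$. We conclude by Lemma~\ref{lem:toric}(1) and Lemma~\ref{lem:triangle}(2).
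\end{proof}

We now make $p-q$ a torsion point of order $N\geq3$. Let $C=\bC/(\bZ+\tau\bZ)$ and $q=-p=\tau/(2N)$. Let $\zeta=e^{2\pi i/N}$, let $\vartheta$ be the odd Jacobi theta function, and put
\[
 \chi(u)=e^{2\pi iu/N}\,\vartheta(u-p)/\vartheta(u-q).
\]
Then $\chi(u+1)=\zeta\chi(u)$, $\chi(u+\tau)=\chi(u)$ and $\chi(u)\chi(-u)=1$. The map $u\oplus u'\mapsto(u+u',\chi(u)\chi(u'))$ has degree one on all the fibres of $C^{(2)}$ except the one through $p\oplus q$. It identifies $X$ with the quotient of $\bC\times\bP^1$ by the maps $(z,w)\mapsto(z+1,\zeta w)$ and $(z,w)\mapsto(z+\tau,w)$, and it sends $E_0$ to $(0,1)$.

For $\lambda\in\bC^*$, the image $\Lambda_\lambda$ of $\bC\times\{\lambda\}$ is a curve of class $NF$ with trivial normal bundle, which we identify with $\bC/(N\bZ+\tau\bZ)$. If $\chi(u)^2=\lambda\zeta^k$, then $u\oplus u$ maps to the point $2u-k$ of $\Lambda_\lambda$. If $u$ is a simple root and the point is not the image of $E_0$, then $\Delta$ meets $\Lambda_\lambda$ transversally there, and distinct $u\in C$ give distinct points.

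\begin{lemma}\label{lem:pairs}
\leavevmode
\begin{enumerate}
\item Let $\tau\to\infty$ along the imaginary axis, and identify $\Lambda_1$ with $\bC^*/t^\bZ$ by $z\mapsto e^{2\pi iz/N}$, where $t=e^{2\pi i\tau/N}$. Each of the $N-2$ roots of $y^{N-1}=1$ other than $1$ is the limit of two distinct points where $\Delta$ meets $\Lambda_1$ transversally. The image of $E_0$ is the point $1$.
\item Let $\tau$ be fixed and $\lambda\to0$. Each of the $N$ points $2p-k$ is the limit of two distinct points where $\Delta$ meets $\Lambda_\lambda$ transversally.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The product formula for $\vartheta$ shows that $\chi(u)^2$ tends to $e^{-4\pi iu(N-1)/N}$, locally uniformly. So $\chi^2=\zeta^{-k}$ has a simple root tending to $k/(2N-2)$, and the corresponding point of $\bC^*$ tends to $e^{2\pi ik/(N-1)}$. For $1\leq k\leq N-2$ we pair $k$ with $k+N-1$.

(2) As $\chi$ has a simple zero at $p$, the equation $\chi^2=\lambda\zeta^k$ has two simple roots tending to $p$.
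\end{proof}

\section{Proof of Theorems~\ref{thm:2} and~\ref{thm:1}}\label{sec:proof}

As in the hyperelliptic case of~\cite{LU}, the first proof rests on a curve with non-torsion normal bundle.

\begin{proof}[Proof of Theorem~\ref{thm:2}]
The normal bundle of $\tilde C_p\simeq C$ is $\cO(p-q)$. On a surface of Picard rank at least $3$, a polyhedral pseudo-effective cone is generated by negative curves~\cite[\S1]{LU}. So if the cone is polyhedral, then $kF\equiv Z$ for some $k>0$ and some effective divisor $Z$ whose components are negative curves. Since $F$ is nef and $F^2=0$, the divisor $Z$ is disjoint from $\tilde C_p$ and $\tilde C_q$. After passing to a multiple, $\cO(Z-k\tilde C_p)$ lies in $\Pic^0(\tilde C^{(2)})$. Restriction to $\tilde C_q$ identifies this group with $\Pic^0(C)$, and the restriction of our bundle is trivial. So the bundle is trivial, and restricting it to $\tilde C_p$ gives $k(p-q)\sim0$.
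\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}(1)]
Since the nef cone is closed, we can assume that $s$ is negative and rational. Suppose that $D_s$ is big. Then there are positive integers $d,m,n$, with $m$ even, $s=-m/d$ and $n>\sqrt{d^2-gm^2}$, such that $V(d,-m)$ contains a non-zero section of multiplicity at least $n$ at $p\oplus q$. Here $d\geq(g+4)m$ or $d=gm$. Put
\[
 h=m/2,\qquad b=d-\sqrt{d^2-gm^2},\qquad b'=d-n .
\]
Then $2db=gm^2+b^2$, and $0\leq b'<b$ because $F$ is nef.

In each case we will choose $N$, $a$, $j_0$ and admissible triples whose lengths satisfy the hypotheses of Corollary~\ref{cor:lengths}. Take an elliptic curve as in Lemma~\ref{lem:pairs}, and let $V$ be the space of sections of $V(d,-m)$ of multiplicity at least $n$ at $p\oplus q$. By the corollary, $V$ contains a non-zero section with diagonal zeros of these lengths at any given distinct points.

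Consider $\gr V$ along a curve $\Lambda=\Lambda_\lambda$, using a global equation $w$ of $\Lambda$ in a neighbourhood of it. At a transversal intersection $\xi$ of $\Delta$ and $\Lambda$ take coordinates $(z,w)$ with $\Delta=\{z=0\}$. Place a diagonal zero of length $\ell$ at $(0,\varepsilon w_0)$ and let $\varepsilon\to0$. In $\gr V$ it becomes a zero of type $(h,\ell)$ at $(\xi,w_0)$, where $w_0$ is arbitrary. We do this at the pairs of points of Lemma~\ref{lem:pairs}. To reach a contradiction it is then enough to check that $V_j=0$ for $j>a$, and that the limits $W_j$ of the spaces $V_j$ satisfy the hypothesis of Proposition~\ref{prop:pairs}.

\smallskip
\emph{Case $d\geq(g+4)m$.} Here $b\leq m/2$. Put $\alpha=d+m$ and $\gamma=b+m\leq3m/2$, so that $2\alpha b=(g-1)m^2+\gamma^2$. Let
\[
 N=\lceil\alpha/(3m)\rceil,\qquad a=\alpha/N,\qquad j_0=\gamma,\qquad r=\lceil(g-1)m/a\rceil .
\]
Then $5m/2\leq a\leq3m$. As $g\geq25$, we get $r\geq8$ and $2r\leq g-1$. Moreover $r\leq N-2$, because $(N-2)a=\alpha-2a\geq(g-1)m$. So Lemma~\ref{lem:pairs}(1) provides $r$ pairs of points on $\Lambda_1$.

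By~\eqref{eq:X}, the elements of $V$ are sections of class $\alpha F+b'G$ on $X$, of multiplicity at least $b'+m$ at the image of $E_0$. Since $G$ is nef, $V_j=0$ for $j>a$. The elements of $V_j$ are sections of a line bundle of degree $Nb'$, and they vanish to order at least $b'+m-j$ at the point $1$. Write the space of sections of this bundle as $\Theta_t(Nb',\mu)$ with $1\leq|\mu|\leq t^{-1}$. By Lemma~\ref{lem:theta}, the number of zeros in $\bC^*\setminus\{1\}$ of a non-zero element of $W_j$ is at most
\[
 Nb'-\max(0,b'+m-j)<\beta(j):=Nb-\max(0,\gamma-j).
\]

It remains to write $\beta$ as the sum of the functions of $r$ admissible triples. The function $\beta-\gamma(1-\gamma/a)\omega$ is affine, and $\gamma(1-\gamma/a)\leq a/4<2h$. Take one triple of type (II) with $2(h-\rho)=\gamma(1-\gamma/a)$. Take four triples of type (III) with
\[
 \ell'=a-\tfrac12\bigl(ra-(g-1)m\bigr)>a/2>m .
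\]
Subtracting these five functions from $\beta$ leaves an affine function $\psi$. It is non-negative, since
\[
 \psi\geq Nb-\gamma-5h\geq\frac{(g-1)m^2}{2a}-4m\geq0 .
\]
Since $\int_0^a\beta=\alpha b-\gamma^2/2=h(g-1)m$, we get $\int_0^a\psi=(r-5)ha$. So $\psi/(r-5)$ is of type (I), and we take it $r-5$ times. The $2r$ lengths exceed $m$ and add up to $2(g-1)m$, as required.

\smallskip
\emph{Case $d=gm$.} Put $N=4$, $a=(g-1)m/4$ and $j_0=a-(m-b)/4$. We use the four pairs of points of Lemma~\ref{lem:pairs}(2). The class of the sections in $V$ is $D'=(g-1)mx+h\Delta-nE$. In genus one $\Delta$ is nef, and $(D'-j\Lambda)\cdot\Delta=8(a-j)$. So $V_j=0$ for $j>a$.

Let $R$ be the strict transform of the curve $\{u\oplus(u+p-q)\mid u\in C\}$. It is irreducible, with $R\equiv\Delta-E$, $R^2=-1$ and $R\cdot\Lambda=4$. A section of $D'-j\Lambda$ vanishes along $R$ to order at least
\[
 -(D'-j\Lambda)\cdot R=m-b'-4(a-j).
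\]
The curve $R$ meets $\tilde C_p$ only at $p\oplus(2p-q)$. So as $\lambda\to0$ the points of $R\cap\Lambda_\lambda$ stay away from the points $2p-k$. The restriction of our line bundle to $\Lambda_\lambda$ has degree $4b'$ and does not depend on $\lambda$. Hence the total order of a non-zero element of $W_j$ at the points $2p-k$ is at most
\[
 4b'-4\max\bigl(0,m-b'-4(a-j)\bigr)<\beta(j):=4b-16\max(0,j-j_0).
\]

Put $\sigma=b-h$. The equation for $b$ reads $(h-\sigma)^2=2(g-1)m\sigma$, and $b<m$, so $0\leq\sigma\leq h/3$. We find
\[
 \beta(0)=4h+4\sigma,\qquad\beta(a)=8\sigma,\qquad\int_0^a\beta=4ha .
\]
Take two triples of type (I) with $\phi(a)=\sigma$, and two of type (II) with $\rho=3\sigma$. The sum of their functions has the same end values and the same integral as $\beta$, and both are affine on $[0,j_0]$ and on $[j_0,a]$. So this sum is $\beta$. The eight lengths are equal to $a>m$ and add up to $2(g-1)m$, as required.
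\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}(2)]
Rational points are dense on the conic $D^2=0$. So it suffices to treat $D=dx+m\eta-nE$, where $d,m,n$ are positive integers and $d^2=gm^2+n^2$. Put $b=d-n$ and suppose that $D$ is big. Apply Proposition~\ref{prop:node}(1) to the multiples of $D$. We see that for every $g'<g$ the class
\[
 D^{g'}=dx+m\eta-nE-m(E_1+\dots+E_{g-g'})
\]
is big on the blow-up of the symmetric product of a very general curve of genus $g'$ at very general points.

\smallskip
\emph{Case $b\geq6m$.} We take $g'=0$, so that $C^{(2)}=\bP^2$ and $\eta=0$. Replace $D$ by a multiple. Then for any $g$ points of $\bC^2$ there is a non-zero polynomial of degree at most $d$, and of degree at most $b$ in $w$, with multiplicity greater than $m$ at each of them.

Let $y=b/m\geq6$, $k=\lceil2y\rceil$ and $k'=\lfloor y^2/2\rfloor$. Then $3k'\geq4k-1$, so every integer which is at least $3k$ is a sum of integers in $[k,k']$. Since $gm^2=b(d+n)\geq b^2$, we have $g\geq\max(y^2,45)\geq3k$. Write $g=\sum k_i$ with $k\leq k_i\leq k'$, and put $h_i=k_im^2/b$ and $\nu_i=h_i/b$. Then $h_i\geq2m$, $\nu_i\leq1/2$ and $\sum h_i=d+n$.

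By Lemma~\ref{lem:triangle}(1), $T(h_i,b)$ bounds $(m^{k_i})$. Let the $i$-th group of points tend to a general point $(z_i,w_i)$ as in Lemma~\ref{lem:limit}, with $c=\nu_i$ and $\kappa$ slightly larger than $h_i$. We get a non-zero polynomial $f$ with the same degree bounds and with $v_i(f)>h_i$ for all $i$.

We apply Lemma~\ref{lem:disc} with $c=1\leq\nu$. Its hypothesis holds, because a polynomial of degree $e$ which is linear in $w$ vanishes at no more than $2e$ general points, and $\nu_i\leq1/2$. We obtain the contradiction
\[
 d\geq\deg f>\sum h_i+b(1-\nu)/2=(b+d+n)/2=d .
\]

\smallskip
\emph{Case $m\leq b\leq6m$.} We take $g'=1$. By~\eqref{eq:X}, $D^1$ is the class of Proposition~\ref{prop:ruled} with $\alpha=d-m$, $k=g-1$ and $m'=b-m$. Take $v=2$ if $b<2m$ and $v=1$ otherwise, so that $vb\geq H$. The condition $\alpha\geq3vH$ reads
\[
 (g-1)m^2+(b-m)^2\geq6vbH .
\]
If $b\leq3m$ the right side is at most $48m^2$. If $b\geq3m$ the condition is $(g-1)m^2\geq(b-m)(5b+m)$, which holds for $g\geq156$. So $D^1$ is nef of square zero, a contradiction.

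\smallskip
\emph{Case $b<m$.} We take $g'=2$. Then $\tilde C^{(2)}$ is the blow-up of the abelian surface $\Pic^2(C)$ at $K_C$ and $p+q$. The exceptional curve over $K_C$ has class $x+\eta$, and the theta divisor has class $2x+\eta$. The involution $y\mapsto K_C+p+q-y$ fixes the theta class and exchanges the two exceptional curves. So it maps $dx+m\eta-nE$ to $d'x-m'\eta-(d'-b)E$, where $d'=d+b-2m$ and $m'=m-b>0$.

Apply Proposition~\ref{prop:node}(2) to the multiples of the image of $D^2$ under this involution, where $D^2$ denotes the class $D^{g'}$ for $g'=2$, and use~\eqref{eq:X}. For divisible $K$ we get a space, of dimension at least $cK^2$ with $c>0$, of sections of class $K((d-m)F+bG)$ on a very general $X$. These sections have multiplicity at least $Km$ at $g-1$ points, one of which is the image of $E_0$. They also have two zeros of type $(Km'/2,Km')$ along $\Delta$.

Write $d-m=\alpha'+\alpha''$, where $2\alpha''b=36m^2$. Then $2\alpha'b=(g-37)m^2+m'^2$. Proposition~\ref{prop:ruled} applies to both $\alpha'$ and $\alpha''$ with $v=\lceil2m/b\rceil$, because $H=2m$ and $vb<3m$.

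Let $V$ be the space of sections of multiplicity at least $Km$ at $36$ of the points, including the image of $E_0$. Take $\gr V$ along $\tilde C_p$. By Proposition~\ref{prop:ruled} for $\alpha''$, its part of degree greater than $K\alpha'$ has dimension $o(K^2)$. The remaining part consists of sections of class $K(\alpha'F+bG)$ on the normal bundle of $\tilde C_p$, which is isomorphic to $X\setminus\tilde C_q$.

We now let the other conditions approach $\tilde C_p$ while rescaling its equation by $\epsilon^2$. The $g-37$ points become very general points of the normal bundle. Near $p\oplus p$ take $z=u+u'$ and $\epsilon^2w=uu'$, and put the two zeros at $u=u'=\pm\epsilon$. Near $w=1$, the diagonal consists of the two curves $z/\sqrt w=\pm2\epsilon$. In the coordinates $(z/\sqrt w,w-1)$, the coefficient of $(w-1)^j$ vanishes at both $\pm2\epsilon$ to order at least $(Km'-j)/2$. So the limit sections have multiplicity at least $Km'$ at $(0,1)$. By Proposition~\ref{prop:ruled} for $\alpha'$, the limit space has dimension $o(K^2)$, a contradiction.
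\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:1}]
Assume that $D_s$ is nef for all $s$ near $s_0$, and write $D_{s_0}=Z+Z'$ with $Z,Z'$ pseudo-effective. The function $Z\cdot D_s$ has a minimum, equal to zero, at $s_0$. So $Z$ is orthogonal to $D_{s_0}$ and to the derivative of $D_s$ at $s_0$, and hence it is proportional to $D_{s_0}$. Thus $D_{s_0}$ is extremal.

Since $D_s\cdot\Delta=2(1+gs)$, the dual of $\mathcal P$ is generated by $x-\eta/g$ and the classes $D_s$ with $-1/g\leq s\leq1/\sqrt g$. The class $x-\eta/g$ is nef, because $D_{-1/g}$ is. So for $g\geq156$ a pseudo-effective class outside $\mathcal P$ is negative on some $D_s$ with $-1/g<s<-1/(g+4)$. Finally, a negative curve spans an extremal ray of $\Eff(\tilde C^{(2)})$, so it lies in $\mathcal P$ only if it is $E$ or $\Delta$.
\end{proof}

The restriction $d\geq(g+4)m$ was used to find enough pairs of points on $\Delta\cap\Lambda_1$, and we have no reason to think that it reflects the existence of a negative curve.

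\begin{question}
Let $C$ and $p\oplus q$ be very general, with $g$ large. Is $D_s$ nef also for $-1/g<s<-1/(g+4)$? Equivalently, are $E$ and $\Delta$ the only negative curves on $\tilde C^{(2)}$?
\end{question}

\end{document}
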